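# Short cycles of standard trees and the rigidity of large-type Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Huang, Osajda and Vaskou on the intersection graph and the quasi-isometric rigidity of large-type Artin groups. We show that a large-type Artin group whose graph is 2-connected is quasi-isometric to no other large-type Artin group. We also prove Crisp's 2005 conjecture on generators for the isomorphisms between connected large-type Artin groups, and Jones's rigid chunks conjecture. The main tool is a sharpening of Sartori's Gauss–Bonnet bound for cycles of standard trees.

## 1. Introduction

Let Γ be a finite simplicial graph whose edges $ab$ carry labels $m_{ab}$. **All labels in this paper are at least 3** (large type). The Artin group $A_\Gamma$ is generated by the vertices of Γ, with one relation $aba\cdots=bab\cdots$ for each edge. Both sides have $m_{ab}$ letters, and their common value is written $\Delta_{ab}$. Let $\mathcal C_\Gamma$ be the Cayley complex of this presentation. Let $I_\Gamma$ be the intersection graph, an analogue of the curve graph that we recall in §2.

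Call Γ *twistless* if it is connected, has at least three vertices, and stays connected when one vertex or two adjacent vertices are deleted. Call Γ *star-rigid* if no nontrivial label-preserving automorphism fixes the star of a vertex pointwise.

### The problems and what was known

**Quasi-isometric rigidity.** Huang, Osajda and Vaskou [HOV, Conjectures 1.3 and 1.10] conjectured the following, the $(3,3,3)$-triangle being a known special case. The group $\operatorname{Aut}(I_\Gamma)$ is locally compact, and all self-quasi-isometries of $A_\Gamma$ come from $\operatorname{Aut}(\mathcal C_\Gamma)$, exactly when Γ is twistless. It is discrete, and they all come from $\operatorname{Aut}(A_\Gamma)$, exactly when Γ is also star-rigid.

Necessity is the elementary direction (see [HOV]). Sufficiency was known in three cases:

- Γ is triangle-free [Cr, HO];
- all labels are at least 6 [BMV, HOV];
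- Γ has a "twistless hierarchy terminating in twistless stars" [HOV], which forces every edge to lie in a triangle.

For example, the triangular prism with all labels 4 was open.

**Isomorphisms.** Each of the following *moves* turns the standard generating set of $A_\Gamma$ into the standard generating set of an Artin presentation of the same group.

- *Global inversion:* invert all generators.
- *Leaf inversion:* if $b$ is an *even leaf*, meaning that it has a single neighbour $a$ and $m_{ab}$ is even, replace $b$ by $(aba)^{-1}$.
- *Twist:* write $\Gamma=\Gamma_1\cup\Gamma_2$, where the $\Gamma_i$ are induced subgraphs meeting in a vertex $s$ or an edge $e$, and conjugate the vertices of $\Gamma_2$ by $w$. In the first case $w\in A_{\Gamma_1}\cup A_{\Gamma_2}$ commutes with $s$. In the second case $w\in\langle\Delta_e\rangle$.

Global conjugations are products of twists. Crisp [Cr, Theorem 1] proved that these moves and graph isomorphisms generate all isomorphisms when the graphs are connected, triangle-free and have at least three vertices. He conjectured that "triangle-free" can be removed. This was proved for complete graphs [V2], for the hierarchies of [HOV], and for labels at least 6 without cut vertices [BMV]. See [JMS] for a combination theorem along cut vertices. Vaskou [V1] decided *when* two large-type Artin groups are isomorphic, without describing all the isomorphisms.

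Jones [J1] conjectured a consequence of Crisp's conjecture, called *rigid chunks*. It is still a hypothesis in [J2] (December 2026).

### New results

**Theorem A.** *Let Γ be twistless and not the $(3,3,3)$-triangle.*

1. *$\operatorname{Aut}(I_\Gamma)\cong\operatorname{Aut}(\mathcal C_\Gamma)$ as topological groups. Every self-quasi-isometry of $A_\Gamma$ is at bounded distance from a unique automorphism of $\mathcal C_\Gamma$. Every finitely generated group quasi-isometric to $A_\Gamma$ acts properly and cocompactly on $\mathcal C_\Gamma$.*
2. *If Γ is star-rigid, then $\operatorname{Aut}(\mathcal C_\Gamma)=A_\Gamma\rtimes(\operatorname{Aut}\Gamma\times\mathbb Z/2)$ is discrete, and every self-quasi-isometry is at bounded distance from a group automorphism. Every finitely generated group quasi-isometric to $A_\Gamma$ is then virtually isomorphic to it.*
3. *If Γ contains no $(3,3,3)$-triangle, every countable group measure equivalent to $A_\Gamma$ maps with finite kernel onto a lattice in $\operatorname{Aut}(\mathcal C_\Gamma)$.*

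The next theorem goes beyond the conjectures, because it allows separating edges.

**Theorem B.** *Let Γ be connected, with at least three vertices and no cut vertex. Let Γ′ be any large-type graph. Then $A_\Gamma$ and $A_{\Gamma'}$ are quasi-isometric if and only if they are isomorphic. The same holds for measure equivalence if Γ′ is connected and neither graph contains a $(3,3,3)$-triangle.*

**Theorem C (Crisp's conjecture).** *Let Γ and Γ′ be connected with at least three vertices, and let $\varphi:A_\Gamma\to A_{\Gamma'}$ be an isomorphism. Then $\varphi(V\Gamma)$ is obtained from $V\Gamma'$ by finitely many moves.*

**Corollary D.** *If Γ is twistless, $\operatorname{Out}(A_\Gamma)$ is finite. Every connected large-type Artin group has rigid chunks.*

By [J1], it follows that $\operatorname{Out}(A_\Gamma)$ is of type VF, and in particular finitely presented, for every connected Γ. The dimension formula and the Tits alternative of [J2] lose their chunk-rigidity hypothesis.

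### Method

Sartori [S] fills a cycle of $k$ standard trees with a disc and applies Gauss–Bonnet to obtain $k\ge\operatorname{girth}\Gamma$. When the girth is at least 5, he shows that the shortest cycles bound a single chamber.

We use this idea at every length. *Every* tile of the disc has at most $k$ sides, and the equality case can be analysed completely. Hence a cycle that is not a mod 2 sum of shorter cycles lies in a single chamber (§3). Such cycles are preserved by graph isomorphisms. They also span the cycle space, which lets us reassemble chambers from them (§4).

## 2. Background

Write $A=A_\Gamma$. Induced subgraphs Λ give subgroups $A_\Lambda\le A$, and $A_\Lambda\cap A_{\Lambda_1}=A_{\Lambda\cap\Lambda_1}$ [vdL]. The *height* is the homomorphism $A\to\mathbb Z$ sending every generator to 1. A *reflection* is a conjugate of a generator.

### The Deligne complex

The Deligne complex $\mathbb D$ is the realisation of the poset of cosets $\{g\}$, $g\langle a\rangle$ and $gA_{ab}$, where $ab$ is an edge. These are its vertices of type 0, 1 and 2. We also call the cosets $g\langle a\rangle$ *lines*.

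In the Moussong metric each triangle is Euclidean, with angle $\pi/2$ at its type 1 vertex and $\pi/2m_{ab}$ at its type 2 vertex. This metric is CAT(0) [CD]. Let $X$ be the graph spanned by the vertices of types 1 and 2.

The fixed set of a reflection $r$ is a convex subtree $T_r\subset X$, called a *standard tree*. Each edge of $X$ and each type 1 vertex is fixed by exactly one reflection. So $T_r$ determines $r$. By convexity, two distinct standard trees are disjoint or meet in one vertex, which has type 2.

The link of $v=gA_{ab}$ is the graph $L_v$ whose vertices are the lines in $v$. It has an edge of length $\pi/m_{ab}$ from $h\langle a\rangle$ to $h\langle b\rangle$ for each $h\in v$. Its combinatorial girth is $2m_{ab}$ [AS, Lemma 6].

**Lemma 2.1.**

(a) *A nontrivial non-backtracking path in $L_v$ whose ends lie in the same standard tree has at least $m_{ab}$ edges.*

(b) *For distinct generators $a,b$, the trees $T_a,T_b$ meet if and only if $ab$ is an edge.*

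(c) *If $ab$ and $xy$ are edges with $gT_a=hT_x$ and $gT_b=hT_y$, then $\{a,b\}=\{x,y\}$ and $g^{-1}h\in\langle\Delta_{ab}\rangle$. Also $\langle\Delta_{ab}\rangle\cap\langle a\rangle=1$.*

*Proof.* (a) If the ends coincide, use the girth. Otherwise their distance is at least π, because the tree is convex.

(b) If $ab$ is an edge, both trees contain $A_{ab}$. Suppose it is not. The link of $\{1\}$ is Γ with edges of length at least $2\pi/3$, so $\langle a\rangle,\{1\},\langle b\rangle$ is a geodesic. It is perpendicular to both trees. A common point would give a triangle with two right angles in a CAT(0) space.

(c) The two trees meet in the single vertex $gA_{ab}=hA_{xy}$. So the edges agree, and $g^{-1}h\in A_{ab}$ normalises $\{a,b\}$. Such elements form the quasi-centre $\langle\Delta_{ab}\rangle$ (see [Cr, Introduction]). Finally, $\Delta_{ab}^2$ is central in $A_{ab}$, while by the girth no nontrivial power of $a$ commutes with $b$. ∎

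### Results we quote

Let Γ be connected. The vertices of $I_\Gamma$ are the commensurability classes of infinite cyclic subgroups whose centraliser is not virtually abelian. Two vertices are adjacent if they have commuting representatives. If Γ has at most two vertices, $I_\Gamma$ has at most one.

**(Q1)** [V1, MV, HOV] If Γ has at least three vertices, each vertex of $I_\Gamma$ has exactly one of three types.

- *Type T:* the class of $\langle r\rangle$, for a reflection $r$ not conjugate to an even leaf. Every nontrivial power of $r$ has centraliser $\langle r\rangle\times F$, with $F$ free and non-abelian.
- *Type D:* the class of the centre of the stabiliser of a type 2 vertex.
- *Type E:* the class of a conjugate of $\langle abcabc\rangle$, where $a,b,c$ span a $(3,3,3)$-triangle.

In types D and E the centraliser is a dihedral Artin group.

The subgraph $\Theta=\Theta_\Gamma$ spanned by types T and D is a bipartite incidence graph. Its vertices are the type 2 vertices of $\mathbb D$ and the standard trees containing at least two of them.

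**(Q2)** [HOV, §1.9] If Γ and Γ′ are connected, and neither is a tree or the $(3,3,3)$-triangle, every isomorphism $I_\Gamma\to I_{\Gamma'}$ preserves types. For the $(3,3,3)$-triangle, $I_\Gamma$ is vertex-transitive.

**(Q3)** [Cr, Proposition 40] For $v=A_{ab}$, an automorphism of $L_v$ fixing the edge 1 pointwise is the identity or is induced by $a\mapsto a^{-1}$, $b\mapsto b^{-1}$.

**(Q4)** [V1] An isomorphism of large-type Artin groups maps the conjugates of the subgroups $A_{ab}$ onto the conjugates of the subgroups $A_{xy}$, and preserves their labels.

**(Q5)** [GHMR] If $m_{ab}$ is odd, $\operatorname{Out}(A_{ab})$ is generated by the global inversion. If $m_{ab}$ is even, $\operatorname{Out}(A_{ab})$ acts faithfully on the abelianisation $\mathbb Za\oplus\mathbb Zb$ and preserves $\{\pm(a+b)\}$.

**(Q6)** [HO, Theorems 10.11 and 10.16, Corollary 1.4; see also HOV] A quasi-isometry $q:A_\Gamma\to A_{\Gamma'}$ induces an isomorphism $q_*:I_\Gamma\to I_{\Gamma'}$, with $q(Z)$ at finite Hausdorff distance from $q_*(Z)$. (In [HO], $I_\Gamma$ appears as the stable subgraph.)

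Suppose also that $\Gamma=\Gamma'$ has at least three vertices, $\operatorname{Out}(A_\Gamma)$ is finite and $q_*=\mathrm{id}$. Then $q$ is at bounded distance from the identity. The bound depends only on Γ and the constants of $q$.

**(Q7)** [HH, Theorems 5 and 6] Let Γ and Γ′ be connected without $(3,3,3)$-triangles. If $A_\Gamma$ and $A_{\Gamma'}$ are measure equivalent, then $I_\Gamma\cong I_{\Gamma'}$. If Γ has no leaf and the natural map $\operatorname{Aut}(\mathcal C_\Gamma)\to\operatorname{Aut}(I_\Gamma)$ is an isomorphism, then the conclusion of Theorem A(3) holds.

## 3. Short cycles

Let $Z(Y)$ be the cycle space of a graph $Y$ over $\mathbb Z/2$. A *cycle* is an embedded circle. It is *relevant* if it is not a sum of strictly shorter cycles; this notion comes from graph theory [Vi]. By induction on length, relevant cycles span $Z(Y)$.

A cycle of length $2k$ in Θ is called a *$k$-gon*. Given $g\in A$ and a cycle γ of Γ, the trees $gT_a$ and the vertices $gA_{ab}$ along γ form a *standard polygon* $P(g,\gamma)$. It determines γ. It also determines $g$, which is the only element common to its type 2 cosets.

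**Theorem 3.1.** *Every $k$-gon is standard or is a sum of standard polygons with fewer than $k$ sides. The relevant cycles of Θ are exactly the polygons $P(g,\gamma)$ with γ relevant in Γ.*

*Proof.* **Step 1: passing to $X$.** All edges of $X$ at a type 1 vertex lie in one standard tree. So an element of $Z(X)$ is a sum of chains, one in each standard tree, with boundaries supported on type 2 vertices.

A chain in a tree $T$ is determined by its boundary, which can be any finite set of even size. The same holds for the star of $T$ in Θ. This gives an isomorphism $Z(\Theta)\cong Z(X)$. It sends $P(g,\gamma)$ to the *standard loop* through the vertices $g\langle a\rangle$ and $gA_{ab}$ along γ.

A *closed trail* is a nontrivial closed path with no repeated edge. A *corner* of a closed trail in $X$ is a passage from one standard tree to another. A $k$-gon corresponds to a closed trail with $k$ corners. We prove by induction on $k$:

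> A closed trail σ with $k$ corners is a standard loop, or a sum of standard loops with fewer than $k$ corners.

Every closed trail has at least three corners, because a tree contains no closed trail and two standard trees share at most one point.

If σ repeats a vertex, it splits there into closed trails with $k'$ and $k''$ corners, where $k'+k''\le k+2$. Then $k',k''<k$, and induction applies. So assume that σ is embedded.

**Step 2: Gauss–Bonnet.** Take a reduced van Kampen diagram $M\to\mathbb D$ for σ. Then $M$ is a disc, and the map is locally injective on vertex links.

Type 0 vertices of $M$ are interior. The triangles around one of them form a *tile*, labelled by the element $g$ to which that vertex maps. Around a tile $Q$ we read a non-backtracking closed walk in Γ, of length $\ell(Q)\ge3$. The tile has $2\ell(Q)$ triangles. The sum of the boundaries of the tiles is σ. Since $M$ is reduced, tiles on the two sides of an edge mapping to $X$ have different labels.

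Give every triangle the angles $\pi/3$, $\pi/2$, $\pi/6$ at its vertices of type 0, 1, 2. These sum to π. A vertex of type 1 or 2 lies in an even number $2j$ of triangles. The girth of $L_v$ and Lemma 2.1(a) give the following table, where $m$ is the label of the vertex.

| Vertex | Constraint | Curvature, in units of $\pi/3$ |
|---|---|---|
| type 0 | $\ell\ge3$ | $6-2\ell$ |
| type 1, interior | $j\ge2$ | $6-3j\le0$ |
| type 1, boundary | $j\ge1$ | $3-3j\le0$ |
| type 2, interior | $j\ge2m\ge6$ | $6-j\le0$ |
| type 2, boundary, not a corner | $j\ge m\ge3$ | $3-j\le0$ |
| corner | $j\ge1$ | $3-j\le2$ |

By Gauss–Bonnet the curvatures sum to 6. Therefore
$$\sum_Q(\ell(Q)-3)\le k-3. \tag{1}$$

Every term is non-negative, so every tile has $\ell\le k$. A closed walk in Γ of length less than $k$ is a sum of cycles of length less than $k$. So we are done unless some tile $Q$ has $\ell(Q)=k$.

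In that case (1) is an equality. All other tiles have $\ell=3$, and all the curvature bounds in the table are attained. In particular, type 1 vertices have $j=2$ in the interior and $j=1$ on the boundary. We may therefore regard the tiles as polygons glued side to side, with type 2 vertices as vertices and type 1 vertices as midpoints of sides.

If $Q$ is the only tile, σ is standard. Assume it is not, so that $Q$ has an interior side.

**Step 3: the case $k\ge4$.** Along this side the walk of $Q$ reads $b,a,c$. The tile on the other side also reads $b,a,c$, and it has length 3. So $bc$ is an edge of Γ. The walk of $Q$ is then the sum of the triangle $abc$ and a closed walk of length $k-1$. All other tiles have length $3<k$, so we are done.

**Step 4: the case $k=3$.** We derive a contradiction. This case is essentially due to Vaskou [V2]; we give a direct proof.

Make each tile a unit equilateral triangle. Then $M$ is flat, and its boundary is straight except for three angles $\pi/3$. So $M$ is an equilateral triangle of side $N\ge2$ with its usual subdivision. By the table, every type 2 vertex other than a corner has label 3.

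Crossing an interior side changes the label from $g$ to $ga^p$, for some generator $a$ and $p\ne0$. Call $p$ the *jump*. Around a vertex of type $ab$, the generators $a$ and $b$ alternate. We use the representation of $\langle a,b\mid aba=bab\rangle$ given by
$$a\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.$$

(i) *At a boundary vertex that is not a corner, the two successive jumps are both $1$ or both $-1$.*

The three tiles have labels $g$, $gb^p$, $gb^pa^q$. The two boundary sides lie in the same standard tree, so $b^pa^q$ conjugates $b$ to $a$. It therefore sends the eigenvector $(0,1)$ of $b$ to a multiple of $(1,0)$. The image is $(q,1-pq)$, so $pq=1$.

(ii) *At an interior vertex, the successive jumps $p_1,\dots,p_6$ satisfy $p_{i+3}=-p_i$. Moreover $(p_1,p_2,p_3)\ne\pm(1,-1,1)$.*

We have $a^{p_1}b^{p_2}a^{p_3}=b^{-p_6}a^{-p_5}b^{-p_4}$. The upper right entries give $p_1+p_3+p_5=p_1p_2p_3$. By symmetry, $p_2+p_4+p_6=p_2p_3p_4$. Heights give $\sum p_i=0$, so $p_2p_3(p_1+p_4)=0$. Hence $p_4=-p_1$, and likewise for the other indices. The first identity now reads $p_1-p_2+p_3=p_1p_2p_3$, which excludes $\pm(1,-1,1)$.

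Let $U_1,V_1,U_2,\dots,V_{N-1},U_N$ be the bottom row of tiles, and let $W_i$ be the tile above $V_i$. By (i), the jumps $U_i\to V_i$ and $V_i\to U_{i+1}$ have a common value $\varepsilon_i=\pm1$. Let $\delta_i$ be the jump $V_i\to W_i$. Applying (i) on the left and right sides of $M$ gives
$$\delta_1=\varepsilon_1,\qquad \delta_{N-1}=-\varepsilon_{N-1}.$$

For $1\le i\le N-2$, the jumps around the apex of $U_{i+1}$ have $p_1=\varepsilon_i$, $p_2=\varepsilon_{i+1}$, $p_3=\delta_{i+1}$ and $p_6=-\delta_i$. By (ii), $\delta_{i+1}=\delta_i$, and $\varepsilon_i=\delta_i$ implies $\varepsilon_{i+1}=\delta_{i+1}$. Thus $\varepsilon_{N-1}=\delta_{N-1}$, a contradiction. This proves the first assertion.

**Step 5: relevant cycles.** A relevant polygon is standard by the first assertion, say $P(g,\gamma)$. Then γ is relevant, because $\gamma\mapsto P(g,\gamma)$ is linear.

Conversely, suppose $P(g,\gamma)$ is a sum of shorter polygons. Then it is a sum of shorter standard polygons. Projecting to $X/A$, which is the subdivision of Γ, writes γ as a sum of shorter cycles. ∎

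## 4. Reassembling chambers

### Two lemmas on graphs

A *chunk* of Γ is a maximal twistless induced subgraph. A *block* is a maximal connected subgraph without a cut vertex of its own. A block with two vertices is a *bridge*. Let $\tau(\Gamma)$ be the bipartite incidence graph between the chunks and the edges of Γ.

**Lemma 4.1.** *Let Γ be connected with at least one edge.*

(a) *$\tau(\Gamma)$ is a forest, with one component $\tau(B)$ for each block $B$. A block that is not a bridge is obtained from the disjoint union of its chunks by identifying their common edges.*

(b) *For each chunk Λ, the relevant cycles of Γ contained in Λ are induced and span $Z(\Lambda)$.*

*Proof.* We prove (a) together with $Z(\Gamma)=\bigoplus_\Lambda Z(\Lambda)$. Chunks and cycles lie in blocks, so assume that Γ is a block. The claims are clear if Γ is an edge or is twistless.

Otherwise $\Gamma=\Gamma_1\cup\Gamma_2$, where the $\Gamma_i$ are smaller 2-connected induced subgraphs meeting in an edge $e$. Each twistless induced subgraph lies in exactly one $\Gamma_i$. So $\tau(\Gamma)$ is the wedge of the $\tau(\Gamma_i)$ at $e$. Also $Z(\Gamma)=Z(\Gamma_1)\oplus Z(\Gamma_2)$. Induction applies.

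A chord splits a cycle into two shorter ones, so relevant cycles are induced. An induced cycle is twistless, so it lies in a chunk. Now (b) follows from the direct sum decomposition. ∎

Let Λ be twistless, and let $R$ be a set of induced cycles spanning $Z(\Lambda)$. For a vertex $a$, define a multigraph $K_a$. Its vertices are the edges of Λ at $a$. Each $\gamma\in R$ through $a$ gives an edge of $K_a$, joining the two edges of γ at $a$.

Call two members of $R$ *linked* if they are consecutive edges of an embedded circuit in some $K_a$. Circuits of length two are allowed.

**Lemma 4.2.** *The equivalence relation on $R$ generated by linking has one class.*

*Proof.* Fix an edge $e=ab$. Define a multigraph $K$ whose vertices are the edges of Λ with exactly one end in $\{a,b\}$. A cycle $\gamma\in R$ that meets $\{a,b\}$ contains exactly two such edges, because γ is induced. Let γ give an edge of $K$ joining them. Thus $K$ consists of $K_a-e$ and $K_b-e$, together with one edge between these two parts for each $\gamma\in R$ containing $e$.

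We claim that $K$ is connected. Let $E$ be the vertex set of a component. Every member of $R$ has an even number of edges in $E$, and hence so does every cycle of Λ. Since $\Lambda-\{a,b\}$ is connected, any two vertices of $K$ lie on a cycle of Λ containing no other vertex of $K$. So $E$ contains every vertex of $K$.

Two members of $R$ through $e$ are linked if they end in the same component of $K_a-e$, or of $K_b-e$. Since $K$ is connected, all members of $R$ through $e$ are equivalent.

Suppose there were several classes. Then the edges of Λ would split into two nonempty sets, with each member of $R$ inside one set. Since $R$ spans, and a cycle contains no smaller nonzero element of $Z(\Lambda)$, every cycle would lie inside one set. But any two edges of a 2-connected graph lie on a common cycle. ∎

### Isomorphisms of Θ

For the rest of this section, Γ and Γ′ are connected with at least three vertices, and $\psi:\Theta_\Gamma\to\Theta_{\Gamma'}$ is a type-preserving isomorphism.

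**Theorem 4.3.** *Let Λ be a chunk of Γ and let $g\in A_\Gamma$.*

1. *There are a unique $h\in A_{\Gamma'}$, chunk Λ′ and graph isomorphism $f:\Lambda\to\Lambda'$ such that $\psi(gT_a)=hT_{f(a)}$ for all $a\in\Lambda$.*
2. *The map $f$ preserves labels. As $g$ varies in its coset, $g\mapsto h$ is a bijection $\Phi:gA_\Lambda\to hA_{\Lambda'}$. It maps each type 2 coset $v\subset gA_\Lambda$ onto $\psi(v)$.*
3. *For each edge $ab$ of Λ there is a sign ε such that*
$$\Phi(gw)=h\,\theta(w)\quad(w\in A_{ab}),\qquad\text{where }\theta(a)=f(a)^\varepsilon,\ \theta(b)=f(b)^\varepsilon.$$
*In particular, Φ is an isomorphism of Cayley complexes.*

*Proof.* (1) Let $R$ be the set of relevant cycles of Γ contained in Λ. By Theorem 3.1, ψ maps $P(g,\gamma)$ to a standard polygon for each $\gamma\in R$. Write $\psi(gT_a)=h_\gamma T_{f_\gamma(a)}$ for $a\in\gamma$.

We show that linked cycles have the same $h_\gamma$. Let $e_0,\gamma_1,e_1,\dots,\gamma_n,e_n=e_0$ be an embedded circuit in $K_a$, with $e_0=ab$. Put
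$$v_i=\psi(gA_{e_i}),\qquad x_i=h_{\gamma_i}\langle f_{\gamma_i}(a)\rangle.$$
Then $v_0,x_1,v_1,\dots,x_n,v_0$ is a closed walk in the tree $\psi(gT_a)$. Since ψ is injective, it visits $v_0$ only at its two ends. Hence $x_1=x_n$, which gives $h_{\gamma_1}^{-1}h_{\gamma_n}\in\langle f_{\gamma_1}(a)\rangle$.

Both $\gamma_1$ and $\gamma_n$ contain $ab$. By Lemma 2.1(c), the same element is a power of $\Delta_{f_{\gamma_1}(a)f_{\gamma_1}(b)}$, and so it is trivial.

By Lemmas 4.1(b) and 4.2, all the $h_\gamma$ equal one element $h$. So $\psi(gT_a)=hT_{f(a)}$ defines an injective map $f$ on the vertices of Λ. By Lemma 2.1(b), $f$ is an isomorphism onto an induced subgraph of Γ′. This subgraph is twistless, so it lies in a chunk Λ′.

Apply the same argument to $\psi^{-1}$, $h$ and Λ′. A standard polygon determines its group element, so we recover $g$. We obtain an embedding of Λ′ as an induced subgraph of Γ, extending $f^{-1}$. Maximality of Λ gives $f(\Lambda)=\Lambda'$. Uniqueness also follows because standard polygons determine their group elements.

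(2) By (1), ψ induces a bijection $(g,\Lambda)\mapsto(h,\Lambda')$ between all such pairs. Call the cosets $gA_e$, for edges $e\subset\Lambda$, the *vertices of the pair*. They are mapped by ψ onto the vertices of the image pair.

Two distinct chunks share at most one edge, and every vertex of a chunk has degree at least 2 in it. Hence $(g,\Lambda)$ and $(g_1,\Lambda_1)$ share at least two vertices exactly when $\Lambda_1=\Lambda$ and $g_1\in g\langle a\rangle$ for some $a\in\Lambda$.

This relation is preserved in both directions, so we obtain the bijection Φ. A type 2 coset $v\subset gA_\Lambda$ is the set of those $u$ for which $v$ is a vertex of $(u,\Lambda)$. Thus $\Phi(v)=\psi(v)$.

Each line is the intersection of two type 2 cosets, so Φ maps lines onto lines. It therefore induces isomorphisms $L_v\to L_{\psi(v)}$. Comparing girths shows that labels are preserved.

(3) Apply (Q3) to these isomorphisms of links. ∎

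**Proposition 4.4.** *Let $B$ be a block of Γ that is not a bridge. For $a\in B$, let $r_a$ be the reflection with $T_{r_a}=\psi(T_a)$. Then there is a block $B'$ of Γ′ such that $\{r_a\}$ is obtained from $VB'$ by a conjugation and twists along edges. The resulting defining graph is $B$, via $a\mapsto r_a$. In particular $A_B\cong A_{B'}$.*

*Proof.* Apply Theorem 4.3 with $g=1$ to each chunk $\Lambda\subset B$, obtaining $h_\Lambda$ and Λ′. For an edge $e$ of $B$, let $e'$ be the edge such that $\psi(A_e)$ is a coset of $A_{e'}$. This defines a map $\tau(B)\to\tau(\Gamma')$.

The map is bijective on the neighbours of each chunk, by 4.3(1). By 4.3(2), ψ matches the chunk cosets containing $A_e$ with those containing $\psi(A_e)$. These correspond to the chunks containing $e$ and $e'$ respectively. So the map is also bijective on the neighbours of $e$. A locally bijective map from a connected graph to a forest is an isomorphism onto a component. Call this component $\tau(B')$.

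Root $\tau(B)$ at a chunk $\Lambda_0$, and conjugate $VB'$ by $h_{\Lambda_0}$. Now work away from the root. Suppose $\Lambda_1$ follows Λ across the edge $e$. By Lemma 2.1(c), $h_{\Lambda_1}=h_\Lambda\Delta_{e'}^n$ for some $n$. At this stage, Λ′ and the whole branch starting at $\Lambda_1'$ have been conjugated by $h_\Lambda$. Conjugate that branch further by $h_\Lambda\Delta_{e'}^nh_\Lambda^{-1}$. By Lemma 4.1(a), this is a twist along an edge.

At the end, each Λ′ has been conjugated by $h_\Lambda$. The generators are then the distinct elements $r_a$. The edges are the pairs $r_ar_b$ with $ab$ an edge of $B$, and they have the same labels. ∎

## 5. Isomorphisms

### Proof of Theorem C

Identify the two groups using φ. We then have one group $A$ with two generating sets $S=V\Gamma$ and $S'=V\Gamma'$. Moves are reversible, so we may apply them to either set.

The types in $I_\Gamma=I_{\Gamma'}$ are the same for $S$ and $S'$. Indeed, by (Q1), type T is distinguished by centralisers that are not 2-generated, and $\langle r\rangle$ is the centre of that centraliser. Type D is distinguished by (Q4). So §4 applies with $\psi=\mathrm{id}$.

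By (Q4), the edges of Γ correspond bijectively to those of Γ′. By Theorem 4.3, edges lying in chunks correspond to each other. Hence so do bridges.

**Step 1: edges.** Let $ab$ be an edge of Γ. Then $A_{ab}=\langle x,y\rangle$, where $\{x,y\}$ is conjugate to an edge of $S'$. If $m_{ab}$ is odd, (Q5) shows that $(a,b)$ is conjugate to $(x^\varepsilon,y^\varepsilon)$ for some sign ε.

Suppose $m_{ab}$ is even, and choose notation so that $a$ is not a leaf. Then $\langle a\rangle$ has type T, so $a=r^\varepsilon$ for an $S'$-reflection $r$. The tree $T_r$ contains an edge at the vertex fixed by $\langle x,y\rangle$. So $r$ is conjugate in $\langle x,y\rangle$ to a generator, say $x$.

By (Q5), the image of $b$ in the abelianisation of $\langle x,y\rangle$ is $\varepsilon y$ or $-\varepsilon(2x+y)$. In the second case $b^{\pm1}$ is not an $S'$-reflection, so $b$ is an even leaf. A leaf inversion then puts us in the first case. In the first case, (Q5) again shows that $(a,b)$ is conjugate to $(x^\varepsilon,y^\varepsilon)$.

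The sign ε is the $S'$-height of both $a$ and $b$. It is the same for all edges, since Γ is connected. After a global inversion if necessary, every edge of $S$ is conjugate to an edge of $S'$. Twists preserve this property.

**Step 2: blocks.** We now have $r_a=a$ in Proposition 4.4. A twist of a block along an edge extends to a twist of the whole graph, which only conjugates the other blocks. Treating the blocks in turn, we arrange that each block $B$ of $S$ is conjugate to a block $B'$ of $S'$, and that $B\mapsto B'$ is a bijection.

The remaining two steps deal with cut vertices. Reductions of this kind appear in [Cr] and [JMS]; we include a direct argument.

**Step 3: sliding.** Two generators are conjugate exactly when they are joined by a path of odd edges. If both lie in a block, such a path exists in that block. For each block $B$ and each conjugacy class κ of reflections meeting $B$, choose a vertex $s(B,\kappa)\in B\cap\kappa$. Make the corresponding choice in $B'$.

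Suppose a branch of Γ is attached to $B$ at $t$, and $tu$ is an odd edge of $B$. Twisting the union of the branch and $tu$ by $\Delta_{tu}$ reattaches the branch at $u$. In this way, slide every branch attached to $B\cap\kappa$ to $s(B,\kappa)$. This only conjugates the other blocks, and does not change which of their vertices are cut vertices. Do this for all pairs $(B,\kappa)$, in both $S$ and $S'$.

Each class κ now contains at most one cut vertex. Otherwise a simple odd path between two of them would produce two cut vertices of κ in one block. So Γ is the disjoint union of its blocks with, for each κ, all the vertices $s(B,\kappa)$ identified. The same holds for Γ′.

The conjugations $B\to B'$ therefore combine to a labelled graph isomorphism. We obtain $\alpha\in\operatorname{Aut}(A)$ with $\alpha(S)=S'$, which acts on each $A_B$ as conjugation by some element $k_B$.

**Step 4: α is a product of twists.** Call a cut vertex *straight* if all blocks containing it have the same $k_B$. If all cut vertices are straight, α is inner. So it suffices to straighten one cut vertex $s$ without affecting the straightness of the others.

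Let $B_1,\dots,B_n$ be the blocks containing $s$, and let $\Gamma_i\supset B_i$ be the branches of Γ at $s$. Let $\mathcal T$ be the group generated by the twists that conjugate one $A_{\Gamma_i}$ by an element of some $A_{B_j}$ commuting with $s$.

Each $\delta\in\mathcal T$ acts on each $A_{\Gamma_i}$ as conjugation by some $d_i$. Replacing α by αδ replaces $k_B$ by $\alpha(d_i)k_B$ for all $B\subset\Gamma_i$. This does not affect the straightness of other cut vertices. Neither does composing with an inner automorphism, so assume $\alpha(s)=s$.

The centraliser of $s$ in $A_{B_i}$ is $\langle s\rangle\times F_i$, where $F_i\neq1$ is its subgroup of height zero. We claim that the centraliser of $s$ in $A$ is
$$C(s)=\langle s\rangle\times(F_1*\cdots*F_n).$$

Consider the Bass–Serre tree of the block decomposition. Its vertices are the cosets of blocks and the lines of cut vertices. For $g\in C(s)$, the path from $\langle s\rangle$ to $g\langle s\rangle$ is fixed by $s$. So each line $u\langle t\rangle$ on it satisfies $utu^{-1}=s$, by height. By Step 3, $t=s$, and so $u\in C(s)$. Hence $C(s)$ is generated by the groups $\langle s\rangle\times F_i$. Normal forms in amalgams give the claim.

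Now α restricts to an automorphism of $F_1*\cdots*F_n$ that is a conjugation on each factor. By the theorem of Fouxe-Rabinovitch (see [MM]), such an automorphism is a product of automorphisms that conjugate one $F_i$ by an element of some $F_j$, with $i=j$ allowed. Each of these is induced by an element of $\mathcal T$. So we may assume that α is the identity on $C(s)$.

Then $k_{B_i}$ centralises $\langle s\rangle\times F_i$. Since free factors are malnormal, it lies in $\langle s\rangle\times F_i$. Precomposing α with the twists that conjugate $A_{\Gamma_i}$ by $k_{B_i}^{-1}$ makes every $k_{B_i}$ trivial. Thus $s$ is straight. ∎

### Proof of Corollary D

If Γ is twistless, the only moves are conjugations and the global inversion. By Theorem C, $\operatorname{Out}(A_\Gamma)$ is a quotient of $\operatorname{Aut}\Gamma\times\mathbb Z/2$, so it is finite.

Jones also counts bridges as chunks. His definition of rigid chunks has two requirements:

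- $\operatorname{Out}(A_\Lambda)$ is finite for each chunk Λ other than an even edge;
- isomorphisms to Artin groups map conjugates of chunk subgroups to conjugates of chunk subgroups.

The first follows from the previous paragraph and (Q5). For the second, the target is connected and of large type [MV], and graphs with at most two vertices are immediate. As at the start of the proof of Theorem C, an isomorphism φ preserves types and bridges. Theorem 4.3(1) gives $\varphi\langle a\rangle=h\langle f(a)\rangle h^{-1}$ for all $a\in\Lambda$. Hence $\varphi(A_\Lambda)=hA_{\Lambda'}h^{-1}$. ∎

## 6. Quasi-isometries and measure equivalence

**Lemma 6.1.** *Let Γ be twistless.*

(a) *An automorphism of $I_\Gamma$ fixing all vertices of type T is the identity.*

(b) *An automorphism of $\mathcal C_\Gamma$ at bounded distance from the identity is the identity.*

*Proof.* (a) Every vertex of type D or E has two distinct neighbours of type T. For the centre of $A_{ab}$, take $a$ and $b$. For $abcabc$, take $b$ and $(abc)b(abc)^{-1}=aca^{-1}$.

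It remains to show that distinct vertices $\langle r\rangle,\langle s\rangle$ of type T have at most one common neighbour. They are not adjacent, so $\langle r,s\rangle$ is not virtually abelian. Every nontrivial element of $C(r)\cap C(s)$ therefore represents a vertex of $I_\Gamma$. By (Q1), it has nonzero height. So $C(r)\cap C(s)$ embeds in $\mathbb Z$, as required.

(b) By the girth of $L_v$, a 2-cell of $\mathcal C_\Gamma$ has at most one edge in each line. Two distinct type 2 cosets meet in at most a line. So 2-cells sharing two edges lie in the same type 2 coset.

Conversely, the $ab$-cells based at $g$ and $ga$ share $m_{ab}-1\ge2$ edges, and likewise for $gb$. The type 2 cosets are thus the vertex sets of the classes of 2-cells generated by sharing two edges. Hence automorphisms of $\mathcal C_\Gamma$ permute them.

The stabilisers of two distinct type 2 vertices have cyclic intersection, since it fixes the geodesic between them. So distinct type 2 cosets are at infinite Hausdorff distance. An automorphism at bounded distance from the identity therefore preserves each of them. It then fixes each element $g$, because $\{g\}=\bigcap_e gA_e$. ∎

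### Proof of Theorem A

(1) By (Q6), there is a homomorphism $\operatorname{Aut}(\mathcal C_\Gamma)\to\operatorname{Aut}(I_\Gamma)$, $\Phi\mapsto\Phi_*$. By Corollary D, the second part of (Q6) applies. Together with Lemma 6.1(b), it shows that this homomorphism is injective.

Let $\psi\in\operatorname{Aut}(I_\Gamma)$. By (Q2), it restricts to a type-preserving automorphism of Θ. Theorem 4.3 with $\Lambda=\Gamma$ gives $\Phi\in\operatorname{Aut}(\mathcal C_\Gamma)$. It maps each line $g\langle a\rangle$ onto a line $h\langle f(a)\rangle$ with $\psi(gT_a)=hT_{f(a)}$. So $\Phi_*$ agrees with ψ on vertices of type T. By Lemma 6.1(a), $\Phi_*=\psi$.

The element $\Phi(g)$ depends only on the values of ψ at the finitely many vertices $gA_e$. Hence $\psi\mapsto\Phi$ is a continuous isomorphism of Polish groups, and therefore a homeomorphism.

Given a self-quasi-isometry $q$, choose Φ with $\Phi_*=q_*$. By (Q6), applied to $\Phi^{-1}q$, the distance from $q$ to Φ is bounded in terms of the constants of $q$. Uniqueness is Lemma 6.1(b).

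A finitely generated group quasi-isometric to $A_\Gamma$ has a proper cobounded quasi-action on it with uniform constants. Replacing each quasi-isometry by the corresponding automorphism gives a proper cocompact action on $\mathcal C_\Gamma$.

(2) Let $\Phi\in\operatorname{Aut}(\mathcal C_\Gamma)$, and let $f_g\in\operatorname{Aut}\Gamma$ be given by Theorem 4.3 at $g$. By 4.3(3), $f_g$ and $f_{ga}$ agree on every edge at $a$. Star-rigidity gives $f_g=f_{ga}$, so $f_g$ does not depend on $g$.

The signs in 4.3(3) agree for type 2 cosets that share a line, so they are all equal. Thus $\Phi(g)=\Phi(1)\theta(g)$ for some $\theta\in\operatorname{Aut}\Gamma\times\mathbb Z/2$. This map is at bounded distance from the group automorphism $g\mapsto\Phi(1)\theta(g)\Phi(1)^{-1}$. The remaining claims follow from (1).

(3) This follows from (1) and (Q7). ∎

### Proof of Theorem B

Isomorphic groups are quasi-isometric and measure equivalent, so only the converse needs proof. In the quasi-isometric case Γ′ is connected, because $A_\Gamma$ is one-ended. In both cases, (Q6) or (Q7) gives an isomorphism $I_\Gamma\to I_{\Gamma'}$.

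The graph $I_\Gamma$ contains a cycle. If Γ′ were a tree, $I_{\Gamma'}$ would contain none, by (Q1) and Theorem 3.1. So Γ′ is not a tree.

If one of the graphs is the $(3,3,3)$-triangle, both intersection graphs are vertex-transitive. By (Q2), the other graph is that triangle too.

Otherwise (Q2) gives a type-preserving isomorphism $\Theta_\Gamma\to\Theta_{\Gamma'}$. Consider the incidence graph between type 2 cosets and chunk cosets. For Γ it is connected, since $\tau(\Gamma)$ is connected and the chunk subgroups generate $A_\Gamma$. By Theorem 4.3(2), it is isomorphic to the corresponding graph for Γ′, which maps onto $\tau(\Gamma')$.

So $\tau(\Gamma')$ is connected, and Γ′ is a single block. Proposition 4.4 now gives $A_\Gamma\cong A_{\Gamma'}$. ∎

## References

- [AS] K. Appel, P. Schupp, *Artin groups and infinite Coxeter groups*, Invent. Math. 72 (1983).
- [BMV] M. Blufstein, A. Martin, N. Vaskou, *Homomorphisms between XL-type Artin groups*, arXiv:2410.19091.
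- [CD] R. Charney, M. Davis, *The K(π,1)-problem for hyperplane complements associated to infinite reflection groups*, J. Amer. Math. Soc. 8 (1995).
- [Cr] J. Crisp, *Automorphisms and abstract commensurators of 2-dimensional Artin groups*, Geom. Topol. 9 (2005), 1381–1441.
- [GHMR] N. Gilbert, J. Howie, V. Metaftsis, E. Raptis, *Tree actions of automorphism groups*, J. Group Theory 3 (2000).
- [HH] C. Horbez, J. Huang, *Boundary amenability and measure equivalence rigidity among two-dimensional Artin groups of hyperbolic type*, arXiv:2004.09325.
- [HO] J. Huang, D. Osajda, *Quasi-Euclidean tilings over 2-dimensional Artin groups and their applications*, arXiv:1711.00122.
- [HOV] J. Huang, D. Osajda, N. Vaskou, *Rigidity and classification results for large-type Artin groups*, arXiv:2407.19940.
- [J1] O. Jones, *Type VF for outer automorphism groups of large-type Artin groups*, arXiv:2410.17129.
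- [J2] O. Jones, *The cohomological dimension and subgroups of outer automorphism groups of large-type Artin groups*, arXiv:2612.17042.
- [JMS] O. Jones, G. Mangioni, G. Sartori, *A combination theorem for the twist conjecture for Artin groups*.
- [MM] D. McCullough, A. Miller, *Symmetric automorphisms of free products*, Mem. Amer. Math. Soc. 122 (1996).
- [MV] A. Martin, N. Vaskou, *Characterising large-type Artin groups*, arXiv:2305.05702.
- [S] G. Sartori, *Isomorphism invariance of the girth of Artin groups*, arXiv:2601.05078.
- [V1] N. Vaskou, *The isomorphism problem for large-type Artin groups*, arXiv:2201.08329.
- [V2] N. Vaskou, *Automorphisms of large-type free-of-infinity Artin groups*, arXiv:2304.06666.
- [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
- [Vi] P. Vismara, *Union of all the minimum cycle bases of a graph*, Electron. J. Combin. 4 (1997).
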